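\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\bE{\mathbb{E}}\def\bT{\mathbb{T}}\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Scalar Parisi Solution and Phase Diagram of the Quantum Sherrington-Kirkpatrick Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The free energy of the Sherrington-Kirkpatrick model in a transverse field is given by a max-min formula over a kernel in imaginary time and a path of such kernels. We prove, at all temperatures and fields, that every maximizing kernel is invariant under time shifts and that the corresponding path can be chosen scalar. The free energy is therefore the value of a classical Parisi functional at a solution of the mean-field equations used in physics. In the absence of a longitudinal field, we also determine the glass transition line exactly. It is given by $J\chi_*=1$, where $\chi_*$ is the susceptibility of one self-interacting spin. Up to and including this line, the overlap vanishes and the free energy has a closed single-spin formula. Beyond it, replica symmetry is broken.
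\end{abstract}

\section{Introduction}

The quantum Sherrington-Kirkpatrick (SK) model is defined on $\bigotimes_{i=1}^N\mathbb{C}^2$ by
\begin{equation}\label{eq:H}
H_N=\frac{J}{\sqrt{2N}}\sum_{i,j=1}^N g_{ij}\sigma_i^z\sigma_j^z+h\sum_{i=1}^N\sigma_i^z+b\sum_{i=1}^N\sigma_i^x .
\end{equation}
Here the $g_{ij}$ are independent standard Gaussians and $\sigma_i^x,\sigma_i^y,\sigma_i^z$ are the Pauli matrices at site $i$. The inverse temperature is absorbed into the coupling $J>0$, the transverse field $b>0$ and the longitudinal field $h\in\bR$. We study the free energy
\[ F=\lim_{N\to\infty}\frac1N\bE\log Z_N,\qquad Z_N=(2\cosh b)^{-N}\tr e^{H_N}. \]

For $b=0$, the limit is the minimum of the Parisi functional over probability measures on $[0,1]$, by the work of Guerra \cite{Gue} and Talagrand \cite{Tal}. If also $h=0$, the glass transition occurs at $J=1$. We refer to \cite{Pan1} for the classical theory.

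For $b>0$, the existence of $F$ is due to Crawford \cite{Cr}. Adhikari and Brennecke \cite{AB} expressed $F$ as a limit, as $d\to\infty$, of Panchenko's variational formulas \cite{Pan2} for spins in $\bR^d$; their parameters $(\beta,h)$ are our $(J/\sqrt2,b)$. Manai and Warzel \cite{MW1} removed this limit. Their formula is a supremum over a kernel, which describes the self-overlap in imaginary time, of an infimum over operator-valued paths. Physicists use a much smaller order parameter, made of one function of time and one probability measure \cite{BM,GL,MH,KZL}. A reduction of this kind is given in \cite{MW1} under the assumption that the self-overlap is self-averaging, and the shift invariance of the self-overlap is stated as a conjecture in \cite{MW2}.

The phase diagram at $h=0$ has been known only in part. The model is paramagnetic for $J<1$ \cite{LRRS} and for $J<b/(4\tanh b)$ \cite{MW3}, and it is a glass at low temperature and weak transverse field \cite{LMRW}. The transition line was found in \cite{MW2} for a modified model, in which the self-overlap term is subtracted from the energy. For \eqref{eq:H}, it was left open in \cite{MW2,MW3}.

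In this paper, we prove the shift invariance and the scalar reduction for all $J,b,h$, without assumptions. For $h=0$, we prove that the transition is continuous and occurs exactly at the instability of the paramagnet considered in the physics literature \cite{BM,MH}. We do not prove that the mean-field equations have only one solution inside the glass phase. We do show that the obvious way to select a solution, by a scalar max-min formula, is false.

\section{Path Integral Formulation and Main Results}

Let $\bT=\bR/\mathbb{Z}$. Let $\nu$ be the law of a path $\tau:\bT\to\{-1,1\}$ that has a uniform initial value and flips at the points of a Poisson process of rate $b$, conditioned to have an even number of points. We write $n(\tau)$ for the number of flips and $\bar\tau=\int\tau$. The inner products of $L^2(\bT)$ and $L^2(\bT^2)$ are denoted by $(\cdot,\cdot)$ and the norms by $\|\cdot\|$. Let $\cL$ be the space of real symmetric kernels in $L^2(\bT^2)$ and $\cL_+$ the cone of positive semidefinite ones. Numbers are identified with constant kernels, and an even function $\rho$ on $\bT$ with the kernel $\rho(s-t)$. Inequalities between kernels are meant pointwise.

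The path integral representation \cite[Appendix B]{LRRS} reads
\[ Z_N=\int d\nu^{\otimes N}e^{\cH_N(\sigma)},\qquad \cH_N=JW_N+h\sum_i\bar\sigma_i,\qquad W_N=\frac1{\sqrt{2N}}\sum_{i,j}g_{ij}(\sigma_i,\sigma_j). \]
We denote the Gibbs measure on paths by $\cG_N$, and averages over independent replicas by $\langle\cdot\rangle$. The overlap and the self-overlap are the kernels
\[ Q(\sigma^1,\sigma^2)(s,t)=\frac1N\sum_i\sigma^1_i(s)\sigma^2_i(t),\qquad R(\sigma)=Q(\sigma,\sigma), \]
and $\bE W_N(\sigma^1)W_N(\sigma^2)=\frac N2\|Q\|^2$. For $y\in\cL$, the self-overlap corrected free energy of \cite{Che,MW1} is
\[ \widehat F_N(J,y)=\frac1N\bE\log\int d\nu^{\otimes N}\exp\Big(\cH_N-\frac{NJ^2}4\|R\|^2+\frac N2(y,R)\Big). \]
By \cite[Section 2]{MW1}, it converges for $y\in\cL_+$ to a limit $\widehat F(J,y)$, which is the infimum of an operator-valued Parisi functional, and
\begin{equation}\label{eq:MW}
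F=\sup_{\rho\in\cL_+}\cF(\rho),\qquad \cF(\rho)=\widehat F(J,J^2\rho)-\frac{J^2}4\|\rho\|^2 .
\end{equation}
From \cite{MW1}, our proofs use only the existence of the limits. We set
\[ \cM=\{\rho\in\cL_+:\cF(\rho)=F\}. \]

Next, we introduce the scalar order parameter. For $y\in\cL$ and $x\in\bR$, let
\[ \psi_y(x)=\log\int d\nu(\tau)\,e^{\frac12(\tau,y\tau)+x\bar\tau}. \]
Let $\nu_{y,x}$ be the corresponding tilted probability measure and $C_{y,x}(s,t)=\int\tau(s)\tau(t)\,d\nu_{y,x}$. We abbreviate $C_y=C_{y,0}$. In particular, $C_0(t)=\cosh(b(1-2t))/\cosh b$ on $[0,1]$, and $\chi_0=\int C_0=(\tanh b)/b$.

For a probability measure $\mu$ on $[0,1]$, let $\Phi=\Phi_{y,\mu}$ solve the Parisi equation
\[ \partial_r\Phi+\frac{J^2}2\big(\Phi_{xx}+\mu([0,r])\Phi_x^2\big)=0,\qquad \Phi(1,x)=\psi_{y-J^2}(x). \]
With $q_\mu=\max\supp\mu$, we have $\Phi(r,\cdot)=\psi_{y-J^2r}$ for $r\ge q_\mu$. Given a Brownian motion $B$, let $X$ solve
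\[ dX_r=J^2\mu([0,r])\Phi_x(r,X_r)\,dr+J\,dB_r,\qquad X_0=h. \]
For $\rho\in\cL$, we take $y=J^2\rho$ and define
\[ \cP(\rho,\mu)=\Phi_{J^2\rho,\mu}(0,h)-\frac{J^2}4\|\rho\|^2+\frac{J^2}4\int r^2d\mu(r). \]
A \emph{mean-field solution} is a pair $(\rho,\mu)$ such that $\rho$ is a continuous even function on $\bT$, the measure $\mu$ minimizes $\cP(\rho,\cdot)$, and
\begin{equation}\label{eq:MF}
\rho=\bE\,C_{K,X_q},\qquad K\geq0,\qquad\text{where } q=q_\mu,\quad K=J^2(\rho-q).
\end{equation}
These equations describe one spin with a ferromagnetic self-interaction $K$ in a static random field. Our first result is the following.

\begin{theorem}\label{thm:scalar}
Let $J,b>0$ and $h\in\bR$.
\begin{enumerate}
\item[(a)] The set $\cM$ is nonempty and compact. For each $\eps>0$, there is $c>0$ such that $\bE\,\cG_N(\dist(R,\cM)>\eps)\le e^{-cN}$ for large $N$.
\item[(b)] Every $\rho\in\cM$ is invariant under time shifts and belongs to a mean-field solution $(\rho,\mu)$, and
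\[ F=\cP(\rho,\mu)=\min_{\mu'}\cP(\rho,\mu'). \]
\end{enumerate}
\end{theorem}

In particular, the self-overlap of the unperturbed model is nearly shift invariant outside an event of exponentially small probability.

For our second result, let $\rho_0=0$ and $\rho_{k+1}=C_{J^2\rho_k}$. By the Griffiths inequality, $\rho_k$ increases to the smallest nonnegative solution $\rho_*$ of $\rho=C_{J^2\rho}$. We set
\[ \chi_*=\chi_*(J,b)=\int_\bT\rho_*(t)\,dt. \]

\begin{theorem}\label{thm:phase}
Let $h=0$ and $b>0$. The equation $J\chi_*(J,b)=1$ has a unique solution $J_c=J_c(b)$, and
\begin{equation}\label{eq:Jc}
\max\Big\{1,\frac b{2\tanh b}\Big\}\le J_c\le\frac b{\tanh b}.
\end{equation}
\begin{enumerate}
\item[(a)] If $J\le J_c$, then $(\rho_*,\delta_0)$ is the only mean-field solution,
\[ F=\log\int d\nu(\tau)\,e^{\frac{J^2}2(\tau,\rho_*\tau)}-\frac{J^2}4\int_\bT\rho_*(t)^2dt, \]
and $\bE\langle\|R-\rho_*\|^2+\|Q\|^2\rangle\to0$ as $N\to\infty$.
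\item[(b)] If $J>J_c$, then $\mu$ is not a Dirac mass for any mean-field solution $(\rho,\mu)$, and $\liminf_N\bE\langle\|Q\|^2\rangle>0$.
\item[(c)] As $J\downarrow J_c$, the pairs in Theorem \ref{thm:scalar}(b) converge to $(\rho_*,\delta_0)$, where $\rho_*$ is taken at $J_c$. The convergence is in $L^2$ for $\rho$ and weak for $\mu$.
\end{enumerate}
\end{theorem}

Part (a) holds at arbitrarily low temperature, where the annealed free energy is no longer correct \cite{LRRS}. If there are several mean-field solutions, which we have not excluded for $J>J_c$ or $h\ne0$, the relevant ones are still selected by \eqref{eq:MW}. One might hope that instead $F=\sup_\rho\inf_\mu\cP(\rho,\mu)$, with $\rho$ ranging over the nonnegative shift invariant kernels in $\cL_+$. This fails.

\begin{proposition}\label{prop:false}
If $h=0$ and $J>4/(\|C_0\|^2-\chi_0^2)$, then $\inf_\mu\cP(C_0,\mu)>F$.
\end{proposition}

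The reduction to scalar paths is thus a property of the maximizers, and does not extend to all shift invariant kernels. We do not rely on the scalar reductions in \cite[Theorem 2.6]{MW1} or \cite{MW2}.

Theorem \ref{thm:scalar} is proved in Section \ref{sec:scalar}. A bound in the spirit of Gaussian domination \cite{DLS} shows that $Q$ is constant in time; see \cite{LMRW} for an earlier use of commutator bounds in this model. The cavity method then gives an equation for each maximizer. Its solutions are analytic, by the parameter trick of \cite{Ang}. Symmetry follows from reflection and unique continuation, an idea that Lopes \cite{Lop} used in the calculus of variations. Theorem \ref{thm:phase} is proved in Section \ref{sec:phase}, using an inequality of Simon-Lieb type \cite{Sim,Lie}.

\section{Scalar Reduction and Proof of Theorem \ref{thm:scalar}}\label{sec:scalar}

We use Gaussian concentration throughout: each logarithmic partition function below differs from its mean by more than $\eps N$ with exponentially small probability. Our first lemma holds for every realization of the disorder.

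\begin{lemma}\label{lem:static}
We have $\cG_N(\sum_in(\sigma_i)>(2b+1)N)\le e^{-N}$. Moreover, for each $\eps>0$, there is $c=c(\eps,b)>0$ such that
\[ \cG_N^{\otimes2}\big(\|Q-Q(0,0)\|>\eps\big)\le4e^{-cN}. \]
\end{lemma}
\begin{proof}
Weighting each flip by $e$ replaces $b$ by $eb$ in $H_N$. Hence $\langle\exp\sum_in(\sigma_i)\rangle\le e^{(e-1)bN}$, which gives the first bound.

For the second, let $A=\sum_ia_i\sigma_i^z$ with $|a_i|\le1$, and write $A(t)=\sum_ia_i\sigma_i(t)$ for the corresponding function of the path. For $\lambda\in\bR$, the operator $H^\lambda=e^{\lambda A}H_Ne^{-\lambda A}$ arises from $H_N$ by replacing each $\sigma_j^x$ with $\cosh(2\lambda a_j)\sigma_j^x+\mathrm{i}\sinh(2\lambda a_j)\sigma_j^y$. Its Hermitian part therefore satisfies
\[ \operatorname{Re}H^\lambda\le H_N+Nb(\cosh2\lambda-1). \]
We apply H\"older's inequality for Schatten norms and the bound $\|e^M\|_p\le\|e^{\operatorname{Re}M}\|_p$ of \cite[Theorem IX.3.1]{Bha}. For $0<t<1$, this gives
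\[ \big\langle e^{\lambda(A(t)-A(0))}\big\rangle=\frac{\tr e^{(1-t)H_N}e^{tH^\lambda}}{\tr e^{H_N}}\le\Big(\frac{\tr e^{\operatorname{Re}H^\lambda}}{\tr e^{H_N}}\Big)^t\le e^{Nb(\cosh2\lambda-1)}. \]
Now condition on the second replica and take $a_i=\sigma_i^2(t)$. By the inequalities of Jensen and Markov, $\iint|Q(s,t)-Q(0,t)|\,ds\,dt$ exceeds $\eta>0$ with probability at most $2\exp(-N\lambda\eta+Nb(\cosh2\lambda-1))$. This is exponentially small if $\lambda>0$ is small. The same bound holds for $\int|Q(0,t)-Q(0,0)|\,dt$. Since $|Q|\le1$, the claim follows.
\end{proof}

Let $\cK\subset\cL_+$ be the closure of the set of all self-overlaps, for all $N$, of configurations with at most $(2b+1)N$ flips. Its elements satisfy $|R|\le1$ and
\[ \iint|R(s+u,t)-R(s,t)|\,ds\,dt\le2(2b+1)|u|, \]
so $\cK$ is compact by the Kolmogorov-Riesz theorem.

\begin{lemma}\label{lem:M}
We have $\cM\subset\cK$, and Theorem \ref{thm:scalar}(a) holds.
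\end{lemma}
\begin{proof}
Completing the square gives
\begin{equation}\label{eq:Zrho}
\cF(\rho)=\lim_N\frac1N\bE\log Z_N^\rho,\qquad Z_N^\rho=\int d\nu^{\otimes N}\exp\Big(\cH_N-\frac{NJ^2}4\|R-\rho\|^2\Big).
\end{equation}
Thus $\cF\le F$, and $\cF$ is jointly continuous in $(J,\rho)$. If $\rho\notin\cK$, then $Z_N^\rho/Z_N$ is exponentially small by Lemma \ref{lem:static}, so $\rho\notin\cM$.

The set $\{\|R-\rho\|\le\delta\}$ contributes at most $e^{NJ^2\delta^2/4}Z_N^\rho$ to $Z_N$. Cover a closed set $A\subset\cK$ by finitely many small balls centered in $A$. For any $\eta>0$, we find that $\{R\in A\}$ contributes at most $\exp N(\max_A\cF+\eta)$, except with exponentially small probability. Taking $A=\cK$ and using Lemma \ref{lem:static} shows that $\max_\cK\cF=F$. Taking $A=\{\rho\in\cK:\dist(\rho,\cM)\ge\eps\}$ then gives the concentration bound.
\end{proof}

The next lemma identifies the free energy at a maximizer, which is not yet known to be shift invariant. For a centered Gaussian variable $U$, we write $\cE(U)=\exp(U-\frac12\Var U)$. The facts on Ruelle cascades and on $\Phi$ that we need are collected in Appendix \ref{app}.

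\begin{lemma}\label{lem:cavity}
Let $\rho\in\cM$.
\begin{enumerate}
\item[(i)] We have $F=\min_\mu\cP(\rho,\mu)$. Every minimizer satisfies $\rho=\bE\,C_{K,X_q}$, with $q$ and $K$ as in \eqref{eq:MF}.
\item[(ii)] There is a minimizer $\mu$ with the following property. For all $\delta,c>0$, there are infinitely many $N$ for which, with probability bounded away from zero,
\[ \cG_N^{\otimes2}\big(\|R(\sigma^1)-\rho\|\le\delta,\ \|R(\sigma^2)-\rho\|\le\delta,\ |Q(0,0)-q_\mu|\le\delta\big)\ge e^{-cN}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Upper bound.} Let $y\in\cL$ and let $\mu$ be finitely supported. On the cascade of $\mu$, take independent Gaussian fields $V_\alpha$ and $z_{i,\alpha}$ with covariances $\frac{J^2}2r_{\alpha\alpha'}^2$ and $J^2r_{\alpha\alpha'}$. Following Guerra \cite{Gue}, we consider the weight
\[ \cE\Big(\sqrt t\,\big(JW_N(\sigma)+\sqrt NV_\alpha\big)+\sqrt{1-t}\,\sum_iz_{i,\alpha}\bar\sigma_i\Big) \]
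with respect to $v_\alpha\,d\nu_{y,h}^{\otimes N}$. By Gaussian integration by parts, the derivative in $t$ of its free energy is $-\frac{J^2}4\bE\langle\|Q-r_{\alpha^1\alpha^2}\|^2\rangle_t\le0$. Evaluating the endpoints with \eqref{eq:RPC} gives
\begin{equation}\label{eq:guerra}
\widehat F_N(J,y)\le\Phi_{y,\mu}(0,h)+\frac{J^2}4\int r^2d\mu .
\end{equation}
By continuity, this holds for all $\mu$. From now on $y=J^2\rho$, so that \eqref{eq:guerra} gives $F=\cF(\rho)\le\cP(\rho,\mu)$.

\emph{Lower bound.} We use the Aizenman-Sims-Starr scheme in the form of \cite[Chapter 3]{Pan1}. To the corrected Hamiltonian, add the standard perturbation
\[ N^{1/3}\sum_{p\ge1}2^{-p}x_p\,g_p(\sigma(0)),\qquad x_p\in[1,2], \]
where the $g_p$ are independent Gaussian processes on $\{-1,1\}^N$ with covariances $Q(0,0)^p$. Its supremum is $o(N)$, in mean and uniformly in $(x_p)$, so it does not change the limiting free energy.

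Let $\cG_N'$ be the perturbed and corrected Gibbs measure with coupling $J_N=J\sqrt{N/(N+1)}$ and with the same $y$. When a spin is added, the expected logarithm of the partition function increases by
\begin{equation}\label{eq:ASS}
\psi_y(h)+\bE\log\Big\langle\int d\nu_{y,h}(\tau)\,\cE(U(\sigma,\tau))\Big\rangle'-\bE\log\big\langle\cE(V(\sigma))\big\rangle'+o(1).
\end{equation}
Here $U$ and $V$ are Gaussian processes independent of $\cG_N'$, with covariances $J_N^2(\tau^1,Q\tau^2)$ and $\frac12J_N^2\|Q\|^2$. Indeed, $\cE$ factorizes over independent summands, and the covariances of the perturbations for $N$ and $N+1$ spins differ by $O(N^{-1/3})$.

The marginal of $\sigma(0)$ under $\cG_N'$ is a perturbed Gibbs measure on $\{-1,1\}^N$, whose logarithmic partition function has fluctuations $O(\sqrt N)$. By \cite[Sections 3.2 and 3.5]{Pan1}, we may thus choose a subsequence and parameters $(x_p)$, depending on $N$, with two properties. First, \eqref{eq:ASS} has a limit that is at most $\widehat F(J,y)$. Second, the array $q_{ll'}=Q(\sigma^l,\sigma^{l'})(0,0)$ converges in law under $\bE\,\cG_N'^{\,\otimes\infty}$ to an array that satisfies the Ghirlanda-Guerra identities. Let $\mu$ be the limiting law of $q_{12}$. By \cite[Chapter 2]{Pan1}, $\mu$ is supported in $[0,1]$, and the limiting off-diagonal array is the weak limit of the cascade arrays of any finitely supported measures converging to $\mu$.

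Since $\rho\in\cM$, we have $N^{-1}\log(Z_N/Z_N^\rho)\to0$ in probability. Also $\sup|W_N|=O(N)$ in probability. Therefore
\begin{equation}\label{eq:density}
\frac{d\cG_N'}{d\cG_N}\le\exp\Big(N\eta_N-\frac{NJ^2}4\|R-\rho\|^2\Big),\qquad\eta_N\to0\text{ in probability}.
\end{equation}
Together with Lemma \ref{lem:static}, this shows that $\|R-\rho\|$ and $\|Q-Q(0,0)\|$ tend to zero under $\bE\,\cG_N'^{\,\otimes2}$. Since $q_\mu\in\supp\mu$, the event in (ii) has $\bE\,\cG_N'^{\,\otimes2}$-probability bounded away from zero along the subsequence. The bound in (ii) now follows from \eqref{eq:density}.

By Lemma \ref{lem:approx}, the two expectations in \eqref{eq:ASS} are uniformly approximated by averages of continuous functions of finitely many overlaps $Q(\sigma^l,\sigma^{l'})$, $l\neq l'$. We may replace these by the constants $q_{ll'}$ and then pass to cascades. By \eqref{eq:RPC}, the limit of \eqref{eq:ASS} is the right side of \eqref{eq:guerra}. Hence $F\ge\cP(\rho,\mu)$, and $\mu$ is a minimizer.

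\emph{The equation.} The bound \eqref{eq:density} also holds for the unperturbed corrected measure, so its mean self-overlap converges to $\rho$. By Jensen's inequality,
\[ \liminf_N\widehat F_N(J,y+k)\ge\widehat F(J,y)+\tfrac12(k,\rho)\qquad\text{for all }k\in\cL. \]
For any minimizer $\mu$, the bound \eqref{eq:guerra} then gives $\Phi_{y+k,\mu}(0,h)-\Phi_{y,\mu}(0,h)\ge\frac12(k,\rho)$. Differentiating at $k=0$ with Lemma \ref{lem:parisi} completes the proof.
\end{proof}

We now show that this equation forces analyticity.

\begin{lemma}\label{lem:analytic}
Let $K\in\cL$ be bounded, and suppose that $K=J^2(\int C_{K,x}\,d\lambda(x)-q)$ for some $q\in\bR$ and some probability measure $\lambda$ on $\bR$. Then $K$ is continuous, and $t\mapsto K(s,t)$ is real analytic on $\bT\setminus\{s\}$ for every $s$.
\end{lemma}
\begin{proof}
The right side of the equation is continuous by dominated convergence, and we take it as our version of $K$. Let $I$ be an interval of length $\ell$ centered at $t_0$, and let $v(t)=\dist(t,I^c)$. For real $|z|<1$, the map $\phi_z(t)=t+zv(t)$ is a homeomorphism of $\bT$ that fixes $I^c$ and has derivative $w=1+zv'$.

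Let $\mathcal B$ be the Banach space of bounded measurable complex symmetric kernels that vanish on $I^c\times I^c$, with the supremum norm. For complex $z$, for $k\in\mathcal B$ and for a path $\tau$ with flips at the times $t_j$, put
\[ D(\tau)=\prod_jw(t_j)\,\exp\Big(xz(v',\tau)+\tfrac12\big(w\tau,(K+k)w\tau\big)-\tfrac12(\tau,K\tau)\Big), \]
where the pairings are extended bilinearly. Define
\[ T_z(k)(s,t)=J^2\int d\lambda(x)\bigg[\frac{\int\tau(s)\tau(t)D\,d\nu_{K,x}}{\int D\,d\nu_{K,x}}-C_{K,x}(s,t)\bigg] \]
outside $I^c\times I^c$, and $T_z(k)=0$ on $I^c\times I^c$.

For real $z$, let $k_z(s,t)=K(\phi_z(s),\phi_z(t))-K(s,t)$. Under $\nu$, the law of $\tau\circ\phi_z$ has density $\prod_jw(t_j)$ with respect to $\nu$. Hence, for $k=k_z$, the quotient above equals $C_{K,x}(\phi_z(s),\phi_z(t))$. The equation for $K$ thus gives $k_z=T_z(k_z)$.

We claim that, for $|z|\le\frac12$ and $\|k\|_\infty\le1$,
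\begin{equation}\label{eq:D}
\int|D-1|\,d\nu_{K,x}\le c_0(\ell+|z|),
\end{equation}
where $c_0$ depends only on $b$ and $\|K\|_\infty$. The two quadratic terms in $D$ differ by $O(\ell)$. For the rest, assume $x\ge0$ by symmetry, and let $L$ be the length of $\{\tau=-1\}$. Since $\int v'=0$, we have $|(v',\tau)|\le2L$, so
\[ \Big|\prod_jw(t_j)\,e^{xz(v',\tau)}-1\Big|\le e^{|z|(n(\tau)+2xL)}-1\le|z|\,e^{n(\tau)+2xL}. \]
Because $x\bar\tau=x-2xL$, the $\nu_{K,x}$-integral of $e^{n(\tau)+2xL}$ is at most $e^{\|K\|_\infty}\int e^{n}d\nu/\nu(\tau\equiv1)$. This proves \eqref{eq:D}.

For small $\ell$ and $|z|$, it follows that $T_z(k)$ is holomorphic in $(z,k)$ and maps the unit ball of $\mathcal B$ into the ball of radius $\frac18$. By Cauchy's estimate, $T_z$ is a contraction on the ball of radius $\frac12$. Its fixed point is the uniform limit of the iterates $T_z^j(0)$, and so is holomorphic in $z$. For small real $z$, the kernel $k_z$ lies in this ball and therefore is the fixed point. Thus $z\mapsto K(s,t_0+z\ell/2)$ is analytic near $0$ whenever $s\notin I$. As $\ell$ can be taken arbitrarily small, the lemma follows.
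\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Fix $\rho\in\cM$, take $\mu$ from Lemma \ref{lem:cavity}(ii), and let $q=q_\mu$. It remains to show that $\rho$ is shift invariant and that $\rho\ge q$.

Let $I=[0,\frac12]$. By Lemmas \ref{lem:cavity} and \ref{lem:analytic}, two elements of $\cM$ that agree on $I\times I$ agree on $I\times\bT$, and then, by symmetry, everywhere. Since $\cM$ is compact, for each $\eps>0$ there is $\delta\in(0,\eps)$ such that
\begin{equation}\label{eq:UC}
\dist(R,\cM)\le\delta\ \text{ and }\ \|R-\rho\|_{L^2(I\times I)}\le\delta\quad\Longrightarrow\quad\|R-\rho\|\le\eps .
\end{equation}

The weight $e^{\cH_N}$ is local in time, and $\nu$ is Markov and reversible. Under $\cG_N$, given $\sigma(0)$ and $\sigma(\frac12)$, the two halves $(\sigma(t))_{t\in I}$ and $(\sigma(-t))_{t\in I}$ are therefore independent and identically distributed.

Fix $n\ge2$. For each of two independent replicas $a=1,2$, keep the configurations at times $0$ and $\frac12$, and draw $n$ conditionally independent halves $\omega^{a,1},\dots,\omega^{a,n}$. For $l\ne l'$, let $\sigma^{a,ll'}$ be the path that equals $\omega^{a,l}(t)$ at time $t\in I$ and $\omega^{a,l'}(t)$ at time $-t$. Each pair $(\sigma^{1,ll'},\sigma^{2,kk'})$ has law $\cG_N^{\otimes2}$. By Lemmas \ref{lem:static} and \ref{lem:M}, there is $c>0$ such that, with probability tending to one over the disorder, the bounds
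\begin{equation}\label{eq:good}
\dist(R(\sigma^{a,ll'}),\cM)\le\delta,\qquad\|Q-Q(0,0)\|\le\delta\ \text{ for }Q=Q(\sigma^{1,ll'},\sigma^{2,kk'})
\end{equation}
hold for all indices outside an event of probability $e^{-cN}$.

Let $E$ be the set of pairs of halves whose self-overlaps are within $\delta$ of $\rho$ in $L^2(I\times I)$ and whose overlap at time zero is within $\delta$ of $q$. By Jensen's inequality, all $n$ pairs $(\omega^{1,l},\omega^{2,l})$ lie in $E$ with probability at least $\cG_N^{\otimes2}(E)^n$. By Lemma \ref{lem:cavity}(ii), this is at least $e^{-cN/2}$ for infinitely many $N$, with probability bounded away from zero. So there is an outcome for which all these pairs lie in $E$ and \eqref{eq:good} holds. For this outcome, \eqref{eq:UC} gives
\begin{equation}\label{eq:glue}
\|R(\sigma^{a,ll'})-\rho\|\le\eps,\qquad\|Q(\sigma^{1,ll'},\sigma^{2,kk'})-q\|\le2\eps .
\end{equation}

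The paths $\sigma^{a,ll'}$ and $\sigma^{a,l'l}$ are mirror images. Letting $\eps\to0$, we conclude that $\rho(s,t)=\rho(-s,-t)$. All time shifts of $\rho$ belong to $\cM$ as well. Hence $\rho$ is invariant under every reflection of $\bT$, and therefore under every shift.

Finally, let $f$ be a bounded probability density on $I$, and set
\[ m^{a,l}=\int_If(t)\,\omega^{a,l}(t)\,dt\in[-1,1]^N,\qquad\gamma=\iint f(s)f(t)\rho(s+t)\,ds\,dt. \]
By \eqref{eq:glue}, up to errors $O(\eps\|f\|^2)$, we have $N^{-1}m^{a,l}\cdot m^{a,l'}=\gamma$ for $l\ne l'$, and $N^{-1}m^{1,l}\cdot m^{2,k}=q$ for all $l,k$. Thus
\[ 0\le\frac1N\Big|\sum_l(m^{1,l}-m^{2,l})\Big|^2\le2n+2n(n-1)\gamma-2n^2q+O(n^2\eps\|f\|^2). \]
Sending $\eps\to0$ and then $n\to\infty$ gives $\gamma\ge q$. Concentrating $f$ at a point yields $\rho\ge q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:false}]
Apply Jensen's inequality with respect to $\nu$ in the first identity of \eqref{eq:RPC}, and evaluate the result with the second. This gives
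\[ \Phi_{y,\mu}(0,0)\ge\frac12(y,C_0)-\frac{J^2}2\chi_0\int r\,d\mu. \]
Since $r^2-2\chi_0r\ge-\chi_0^2$, we obtain $\cP(C_0,\mu)\ge\frac{J^2}4(\|C_0\|^2-\chi_0^2)$ for every $\mu$. On the other hand, the largest eigenvalue of $(g+g^T)/\sqrt{2N}$ tends to $2$ in mean, so $F\le J$.
\end{proof}

\section{Phase Diagram and Proof of Theorem \ref{thm:phase}}\label{sec:phase}

In this section $h=0$. For a continuous even function $K$, let
\[ \Gamma_{K,x}=C_{K,x}-\psi_K'(x)^2 \]
be the truncated correlation function, so that $\int\Gamma_{K,x}=\psi_K''(x)$. The following comparison is proved in Appendix \ref{app}. Here $*$ denotes convolution on $\bT$.

\begin{lemma}\label{lem:SL}
For continuous even functions $K,K'\ge0$ and all $x\in\bR$,
\[ 0\le\Gamma_{K,x}\le C_{K'}+C_{K'}*(K-K')_+*\Gamma_{K,x}. \]
In particular, $\Gamma_{K,x}\le C_{K'}$ if $K\le K'$.
\end{lemma}

For a mean-field solution, put $u(r)=\bE\,\Phi_x(r,X_r)^2$. Lemma \ref{lem:parisi} gives
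\begin{equation}\label{eq:stab}
u(r)=r,\qquad u'(r)=J^2\,\bE\,\Phi_{xx}(r,X_r)^2\le1\qquad\text{for }r\in\supp\mu .
\end{equation}
We also note that $\psi_K''$ is positive, analytic and integrable, so it takes each value only on a discrete set. Moreover, $X_q$ has a density if $q>0$. The next lemma is what excludes a discontinuous transition.

\begin{lemma}\label{lem:gap}
Let $(\rho,\mu)$ be a mean-field solution with $q=q_\mu>0$. Then $\mu$ is not a Dirac mass, and $\sup_x\psi_K''(x)>1/J$.
\end{lemma}
\begin{proof}
Write $\psi=\psi_K=\Phi(q,\cdot)$. If $\mu=\delta_q$, then $X_q$ is a centered Gaussian of variance $J^2q$. As $\psi'$ is odd and not linear, the Gaussian Poincar\'e inequality and \eqref{eq:stab} give
\[ q=\bE\,\psi'(X_q)^2<J^2q\,\bE\,\psi''(X_q)^2\le q, \]
which is impossible.

Now suppose that $\psi''\le1/J$. Then $u'(q)<1$. Since $u(r)=r$ on $\supp\mu$, the point $q$ is isolated in the support. Let $p<q$ be the next point of the support, and set $\Delta=q-p$ and $m=\mu([0,p])$. Given $X_p=x_0$, the variable $X_q$ has a density proportional to
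\[ \exp\big(m\psi(x)-(x-x_0)^2/(2J^2\Delta)\big), \]
and $\Phi_x(p,x_0)=\bE[\psi'(X_q)\mid X_p=x_0]$. Differentiating in $x_0$ yields
\[ J^2\Delta\,\Phi_{xx}(p,X_p)=\Cov(X_q,\psi'(X_q)\mid X_p). \]
For $x\ne x'$, we have $(\psi'(x)-\psi'(x'))^2<J^{-1}(x-x')(\psi'(x)-\psi'(x'))$. Using \eqref{eq:stab} at both $p$ and $q$, we arrive at the contradiction
\begin{align*}
\Delta=u(q)-u(p)=\bE\Var(\psi'(X_q)\mid X_p)&<\frac1J\,\bE\Cov(X_q,\psi'(X_q)\mid X_p)\\
&=J\Delta\,\bE\,\Phi_{xx}(p,X_p)\le\Delta.\qedhere
\end{align*}
\end{proof}

We next connect the measure $\mu$ with the overlap of the unperturbed model. For each $\rho\in\cM$, fix a measure $\mu_\rho$ as in Theorem \ref{thm:scalar}(b).

\begin{lemma}\label{lem:overlap}
If $\mu_\rho=\delta_0$ for all $\rho\in\cM$, then $\bE\langle\|Q\|^2\rangle\to0$. If $\mu_\rho\ne\delta_0$ for all $\rho\in\cM$, then $\liminf_N\bE\langle\|Q\|^2\rangle>0$.
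\end{lemma}
\begin{proof}
Let $Y=\|R\|^2-2W_N/(JN)$. Gaussian integration by parts gives $\bE\langle Y\rangle=\bE\langle\|Q\|^2\rangle$, and $\bE\sup_\sigma Y^2$ is bounded in $N$. Fix $\rho\in\cM$ and put $a_\rho=\int r^2d\mu_\rho$. We claim that for each $\delta>0$, there is $\eps>0$ such that
\begin{equation}\label{eq:Y}
\bE\,\cG_N\big(\|R-\rho\|<\eps,\ |Y-a_\rho|>\delta\big)\to0 .
\end{equation}

For $J'$ close to $J$, apply \eqref{eq:guerra} at coupling $J'$, with $y=J^2\rho$ and with the image of $\mu_\rho$ under $r\mapsto(J/J')^2r$. This is allowed because $q_{\mu_\rho}<1$. By \eqref{eq:RPC}, the rescaling leaves $\Phi(0,0)$ unchanged. Hence the free energy at coupling $J'$, restricted to $\{\|R-\rho\|<\eps\}$, is at most $\varphi(J')+O(\eps)$, where
\[ \varphi(J')=\Phi_{y,\mu_\rho}(0,0)+\frac{J^4}{4J'^2}\,a_\rho+\Big(\frac{J'^2}4-\frac{J^2}2\Big)\|\rho\|^2 . \]
We have $\varphi(J)=F$ and $\varphi'(J)=\frac J2(\|\rho\|^2-a_\rho)$. Use the exponential Markov inequality with $J'=J\pm\theta$. With probability tending to one, the set $\{\|R-\rho\|<\eps,\ |W_N/N-\varphi'(J)|>\eta\}$ then has Gibbs measure at most $2\exp N(-\theta\eta+O(\theta^2+\eps))$. Choosing first $\eta$, then $\theta$, then $\eps$ small proves \eqref{eq:Y}.

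Finitely many such balls cover a neighborhood of $\cM$, and their union has probability tending to one by Theorem \ref{thm:scalar}(a). The first assertion follows by taking $\delta$ arbitrarily small, and the second by taking $\delta=a_\rho/2$ for each $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Each iterate $\rho_k$ is continuous and nondecreasing in $J$. Hence $J\chi_*$ is strictly increasing and left-continuous in $J$. Since $\chi_0\le\chi_*\le1$, the set $\{J>0:J\chi_*\le1\}$ is an interval $(0,J_c]$ with $1\le J_c\le1/\chi_0$.

Suppose that $J\chi_0\le\frac12$. Lemma \ref{lem:SL} with $K'=0$ and $x=0$ gives
\[ \int\rho_{k+1}\le\chi_0+J^2\chi_0\int\rho_k\int\rho_{k+1}. \]
By induction, $\int\rho_k\le1/J$ for all $k$, so $J\le J_c$. This proves \eqref{eq:Jc}. The identity $J_c\chi_*=1$ is shown at the end.

Let $(\rho,\mu)$ be any mean-field solution, and put $\Gamma=\bE\,\Gamma_{K,X_q}$. By \eqref{eq:MF} and \eqref{eq:stab},
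\[ K=J^2\Gamma,\qquad\int\Gamma=\bE\,\psi_K''(X_q)\le\frac1J. \]
The inequality is strict if $q>0$, because $\psi_K''(X_q)$ is then not constant. Let $K_*=J^2\rho_*$ and $d=(K-K_*)_+$. Averaging Lemma \ref{lem:SL} over $x=X_q$, with $K'=K_*$, gives $d\le J^2\rho_**d*\Gamma$. Therefore
\begin{equation}\label{eq:contract}
\int d\le(J\chi_*)\Big(J\int\Gamma\Big)\int d .
\end{equation}
If $q=0$, then $\rho=\Gamma=C_{J^2\rho}$. By the minimality of $\rho_*$, we obtain
\begin{equation}\label{eq:q0}
q=0\quad\Longrightarrow\quad\rho\ge\rho_*\ \text{ and }\ J\chi_*\le J\int\rho\le1 .
\end{equation}

(a) Let $J\le J_c$. If $q>0$, then \eqref{eq:contract} forces $K\le K_*$. Lemma \ref{lem:SL} then gives $\psi_K''\le\chi_*\le1/J$, which contradicts Lemma \ref{lem:gap}. So $q=0$. If $J\chi_*<1$, then \eqref{eq:contract} and \eqref{eq:q0} give $\rho=\rho_*$. If $J\chi_*=1$, the same follows from \eqref{eq:q0} alone. Thus $(\rho_*,\delta_0)$ is the only possible solution. By Theorem \ref{thm:scalar}, it is a solution, $\cM=\{\rho_*\}$ and $F=\cP(\rho_*,\delta_0)$. The convergence of $R$ and $Q$ follows from Theorem \ref{thm:scalar}(a) and Lemma \ref{lem:overlap}.

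(b) If $J>J_c$, then \eqref{eq:q0} shows that $q>0$ for every solution. We conclude with Lemmas \ref{lem:gap} and \ref{lem:overlap}.

(c) Let $J_k\downarrow J_c$, let $(\rho^k,\mu^k)$ be pairs from Theorem \ref{thm:scalar}(b), and let $\rho_*$ be taken at $J_c$. The compact set $\cK$ does not depend on $J$, and $\cF$ is jointly continuous. Hence $\rho^k$ converges to the unique maximizer $\rho_*$ at $J_c$. Any limit point $\mu$ of $(\mu^k)$ minimizes $\cP(\rho_*,\cdot)$ and satisfies $q_\mu\le\rho_*$. By Lemma \ref{lem:cavity}(i), the pair $(\rho_*,\mu)$ is a mean-field solution, so $\mu=\delta_0$ by (a).

Finally, apply Lemma \ref{lem:gap} to $(\rho^k,\mu^k)$, and then Lemma \ref{lem:SL} with $K'=J_k^2\rho^k$. This gives $1/J_k<\int C_{J_k^2\rho^k}$. In the limit, we obtain $J_c\chi_*\ge1$, and hence equality.
\end{proof}

\appendix
\section{Auxiliary Results}\label{app}

We first recall two identities for Ruelle cascades \cite[Chapter 2]{Pan1}. For a finitely supported $\mu$, let $(v_\alpha)$ be the cascade whose overlap $r_{\alpha\alpha'}$ has law $\mu$. Let $z_\alpha$ and $V_\alpha$ be Gaussian fields with covariances $J^2r_{\alpha\alpha'}$ and $\kappa(r_{\alpha\alpha'})$, where $\kappa\geq0$ is nondecreasing. Then
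\begin{equation}\label{eq:RPC}
\begin{split}
\Phi_{y,\mu}(0,h)&=\bE\log\sum_\alpha v_\alpha\int d\nu(\tau)\,e^{\frac12(\tau,y\tau)+h\bar\tau}\,\cE(z_\alpha\bar\tau),\\
\bE\log\sum_\alpha v_\alpha\,\cE(V_\alpha)&=-\frac12\int\kappa\,d\mu .
\end{split}
\end{equation}
The following is the argument of \cite[Theorem 1.3]{Pan1}.

\begin{lemma}\label{lem:approx}
Let $M,\eps>0$. There are $n$ and a bounded continuous function $f$ with the following property. For every random probability measure $\langle\cdot\rangle$ and every independent centered Gaussian process $U$ with covariance $\Sigma$ bounded by $M$,
\[ \big|\bE\log\langle\cE(U)\rangle-\bE\big\langle f\big((\Sigma(\xi^l,\xi^{l'}))_{1\le l<l'\le n}\big)\big\rangle\big|\le\eps, \]
where the $\xi^l$ are replicas.
\end{lemma}
\begin{proof}
Let $\widetilde U=U+(M-\Var U)^{1/2}\zeta$, with $\zeta$ an independent standard Gaussian. Then $\cE(U)=e^{-M/2}\bE_\zeta e^{\widetilde U}$. Truncating $\widetilde U$ at $\pm a$ changes $\bE\log\langle\cE(U)\rangle$ by an amount that tends to zero as $a\to\infty$, uniformly in the data. Next, approximate the logarithm on $[e^{-a},e^a]$ by a polynomial. Each resulting moment is the replica average of a continuous function of the covariance matrix of the $\widetilde U(\xi^l)$, taken with independent copies of $\zeta$. The diagonal entries of this matrix equal $M$.
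\end{proof}

All $x$-derivatives of $\psi_y$ of positive order are bounded, and $|\psi_y'|<1$. The Parisi equation therefore has the same regularity as for the terminal condition $\log\cosh$ \cite{AC,JT}. We include the derivation of the optimality conditions, which for $\log\cosh$ can be found in \cite{AC}.

\begin{lemma}\label{lem:parisi}
The quantity $\Phi_{y,\mu}(0,h)$ is continuous in $(J,y,\mu)$. Its derivative in $y$ in the direction $k\in\cL$ is $\frac12(k,\bE\,C_{y-J^2q,X_q})$, where $q=q_\mu$. If $\mu$ minimizes $\cP(\rho,\cdot)$, then $q_\mu<1$ and \eqref{eq:stab} holds.
\end{lemma}
\begin{proof}
Let $\Phi$ and $\widetilde\Phi$ correspond to $(y,\mu)$ and $(\widetilde y,\widetilde\mu)$. Their difference solves a linear equation, and It\^o's formula gives, for $T\in[0,1]$,
\[ (\widetilde\Phi-\Phi)(0,h)=\bE\Big[(\widetilde\Phi-\Phi)(T,\widetilde X_T)+\frac{J^2}2\int_0^T(\widetilde\mu-\mu)([0,r])\,\Phi_x(r,\widetilde X_r)^2dr\Big]. \]
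Here $\widetilde X$ is defined like $X$, but with drift $\frac{J^2}2\widetilde\mu([0,r])(\Phi_x+\widetilde\Phi_x)$. Taking $T=1$ gives continuity in $(y,\mu)$, and continuity in $J$ follows by rescaling $r$. Taking $T=q$ and $\widetilde\mu=\mu$ gives the derivative in $y$.

The same identity shows that the derivative of $\cP(\rho,\cdot)$ at $\mu$ in the direction $\widetilde\mu-\mu$ is
\[ \frac{J^2}2\int f\,d(\widetilde\mu-\mu),\qquad f(r)=\int_r^1(u(s)-s)\,ds. \]
A minimizing $\mu$ is thus supported on the minimizers of $f$. Now $f'(1)>0$ and $f'(0)\le0$. Hence $1$ is not a minimizer, and $f'=0$, $f''\ge0$ at every minimizer. Since $d\Phi_x(r,X_r)=J\Phi_{xx}(r,X_r)\,dB_r$, this is \eqref{eq:stab}.
\end{proof}

It remains to prove the comparison inequality. We combine the Simon-Lieb argument \cite{Sim,Lie} with the standard conditioning on the cluster of a ghost vertex, as used for instance in \cite{DT}.

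\begin{proof}[Proof of Lemma \ref{lem:SL}]
By symmetry, assume $x\ge0$. Under $\nu$, the values of $\tau$ on a grid of mesh $1/M$ form a ferromagnetic Ising ring. Replace the integrals in the tilt by Riemann sums. The resulting densities converge in $L^1(\nu)$, so the correlation functions converge uniformly.

It therefore suffices to treat a finite Ising ferromagnet with couplings $A_{uv}\geq0$, a nonnegative field and truncated two-point matrix $\Gamma$. For a set of sites $S$, let $C_A^S$ be the zero-field two-point matrix of the model restricted to $S$, extended by zero. We omit $S$ when it contains all sites. We must show that, entrywise,
\begin{equation}\label{eq:SLd}
0\le\Gamma\le C_{A'}+C_{A'}(A-A')_+\Gamma\qquad\text{for all }A'\geq0 .
\end{equation}
By the Griffiths inequality, $C_A^S$ is nondecreasing in $A$ and in $S$. We may thus assume $A'\le A$.

A current $\mathbf n$ assigns nonnegative integers to the edges. It has weight $w(\mathbf n)=\prod_eA_e^{\mathbf n_e}/\mathbf n_e!$, and its sources $\partial\mathbf n$ are the vertices of odd total current. Source sets are added modulo $2$. We use the switching lemma in the form of \cite[Lemma 2.2]{ADS}. Let $\mathbf n_1$ range over currents on a graph and $\mathbf n_2$ over currents on a subgraph. Then
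\[ \sum_{\substack{\partial\mathbf n_1=B\\ \partial\mathbf n_2=\{a\}+\{u\}}}w(\mathbf n_1)w(\mathbf n_2)=\sum_{\substack{\partial\mathbf n_1=B+\{a\}+\{u\}\\ \partial\mathbf n_2=\emptyset}}w(\mathbf n_1)w(\mathbf n_2)\,\mathbf 1[a\leftrightarrow u], \]
where $\leftrightarrow$ means connection by edges of the subgraph on which $\mathbf n_1+\mathbf n_2>0$.

First take zero field. Split each edge into an old edge with coupling $A'_{uv}$ and a new edge with coupling $(A-A')_{uv}$, and let the old edges form the subgraph. By switching, $C_A(a,c)-C_{A'}(a,c)$ is the normalized weight of the pairs with $\partial\mathbf n_1=\{a\}+\{c\}$, $\partial\mathbf n_2=\emptyset$ and $a\not\leftrightarrow c$. For such a pair, the cluster of $a$ contains exactly one source of $\mathbf n_1$. So some new edge $uv$ with $a\leftrightarrow u$ carries positive current. Removing one unit from this edge extracts a factor of at most $(A-A')_{uv}$ and adds $\{u\}+\{v\}$ to the sources. Switching along $a\leftrightarrow u$ bounds the resulting sum by $C_{A'}(a,u)(A-A')_{uv}C_A(v,c)$. We sum over $u,v$ and apply this within a set $S$, which gives
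\begin{equation}\label{eq:SL0}
C_A^S\le C_{A'}^S+C_{A'}^S(A-A')C_A^S\le C_{A'}+C_{A'}(A-A')C_A^S .
\end{equation}

Now represent the field by edges to a ghost vertex, and let both currents live on the full graph. By switching, $\Gamma(a,c)$ is the normalized weight of the pairs with $\partial\mathbf n_1=\{a\}+\{c\}$ and $\partial\mathbf n_2=\emptyset$ in which $a$ is not connected to the ghost. Condition on the set $S$ of sites not connected to the ghost. It contains $a$, and by parity also $c$. No current leaves $S$, and the currents inside $S$ are constrained only by their sources. Hence
\[ \Gamma=\sum_Sp(S)\,C_A^S, \]
where $p$ is the law of $S$ for two independent sourceless currents. Averaging \eqref{eq:SL0} with respect to $p$ proves \eqref{eq:SLd}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} A. Adhikari, C. Brennecke. Free energy of the quantum Sherrington-Kirkpatrick spin-glass model with transverse field. \emph{J. Math. Phys.} 61 (2020).
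\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{Ang} S. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh A} 115 (1990).
\bibitem{AC} A. Auffinger, W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161 (2015).
\bibitem{Bha} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{BM} A. J. Bray, M. A. Moore. Replica theory of quantum spin glasses. \emph{J. Phys. C} 13 (1980).
\bibitem{Che} H.-B. Chen. Self-overlap correction simplifies the Parisi formula for vector spins. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Cr} N. Crawford. Thermodynamics and universality for mean field quantum spin glasses. \emph{Comm. Math. Phys.} 274 (2007).
\bibitem{DT} H. Duminil-Copin, V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).
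\bibitem{DLS} F. J. Dyson, E. H. Lieb, B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18 (1978).
\bibitem{GL} Y. Y. Goldschmidt, P.-Y. Lai. Ising spin glass in a transverse field: replica-symmetry-breaking solution. \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{JT} A. Jagannath, I. Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.} 144 (2016).
\bibitem{KZL} A. Kiss, G. Zar\'and, I. Lovas. Complete replica solution for the transverse field Sherrington-Kirkpatrick spin glass model with continuous-time quantum Monte Carlo method. \emph{Phys. Rev. B} 109 (2024).
\bibitem{LMRW} H. Leschke, C. Manai, R. Ruder, S. Warzel. Existence of replica-symmetry breaking in quantum glasses. \emph{Phys. Rev. Lett.} 127 (2021).
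\bibitem{LRRS} H. Leschke, S. Rothlauf, R. Ruder, W. Spitzer. The free energy of a quantum Sherrington-Kirkpatrick spin-glass model for weak disorder. \emph{J. Stat. Phys.} 182 (2021).
\bibitem{Lie} E. H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77 (1980).
\bibitem{Lop} O. Lopes. Radial symmetry of minimizers for some translation and rotation invariant functionals. \emph{J. Differential Equations} 124 (1996).
\bibitem{MW1} C. Manai, S. Warzel. A Parisi formula for quantum spin glasses. \emph{Electron. J. Probab.} 30 (2025); arXiv:2403.06155.
\bibitem{MW2} C. Manai, S. Warzel. The quantum Almeida-Thouless line in the self-overlap-corrected quantum Sherrington-Kirkpatrick model. arXiv:2605.19800.
\bibitem{MW3} C. Manai, S. Warzel. Correlation inequalities for transversal field models with application to quantum glasses. arXiv:2608.23177.
\bibitem{MH} J. Miller, D. A. Huse. Zero-temperature critical behavior of the infinite-range quantum Ising spin glass. \emph{Phys. Rev. Lett.} 70 (1993).
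\bibitem{Pan1} D. Panchenko. \emph{The Sherrington-Kirkpatrick Model}. Springer, 2013.
\bibitem{Pan2} D. Panchenko. Free energy in the mixed $p$-spin models with vector spins. \emph{Ann. Probab.} 46 (2018).
\bibitem{Sim} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980).
\bibitem{Tal} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006).
\end{thebibliography}
\end{document}
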